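\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\sD}{{\mathsf D}}
\newcommand{\sM}{{\mathsf M}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\sV}{{\mathsf V}}
\newcommand{\sZ}{{\mathsf Z}}
\newcommand{\sh}{{\mathsf h}}
\newcommand{\bq}{{\mathbf q}}
\newcommand{\ep}{\epsilon}
\newcommand{\vac}{|0\rangle}
\newcommand{\Mbar}{\overline{\mathcal M}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Exp}{Exp}
\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
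\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Integrality of Five-Partition Hodge Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Zhou's formula for two-partition Hodge integrals to five Hodge classes and five partitions. The weights are subject only to the Calabi--Yau condition. After a framing operator is removed from each leg, the coefficients are Laurent polynomials over $\bZ$ divided by quantum numbers of a prescribed form. For two and three partitions we give explicit expressions. As a consequence, Schuler's integrality conjecture for membrane indices holds for all toric Calabi--Yau fivefolds, and for all Calabi--Yau fivefolds of GKM type.
\end{abstract}
\maketitle

\section{Introduction}

Hodge integrals are the intersection numbers of $\psi$ and $\lambda$ classes on $\Mbar_{g,n}$. Localization \cite{GP} reduces equivariant Gromov--Witten invariants to such numbers, with one factor
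$$\Lambda_g^\vee(x)=x^g-\lambda_1x^{g-1}+\cdots+(-1)^g\lambda_g$$
for each tangent weight $x$ at a fixed point.

For the class $\Lambda_g^\vee(x)\Lambda_g^\vee(y)\Lambda_g^\vee(-x-y)$ the resulting series are known in all genera. One partition gives the Mari\~no--Vafa formula \cite{LLZ1,OP}. The formula for two partitions was conjectured by Zhou \cite{Zho} and proved in \cite{LLZ2}. Three partitions give the topological vertex \cite{LLLZ,MOOP,NT}. With $\tau=y/x$ and the initial value found in \cite[\S6]{Zho}, Zhou's formula states that the disconnected two-partition series is
\begin{equation}\label{eq:Zhou}
e^{\sqrt{-1}((\tau+1)\kappa^++(\tau^{-1}+1)\kappa^-)\lambda/2}
\exp\sum_{k\ge1}\frac1k\left(\frac{(-1)^{k-1}(p_k^++p_k^-)}{2\sqrt{-1}\sin(k\lambda/2)}+p_k^+p_k^-\right).
\end{equation}
Here $\kappa^\pm$ multiplies $s_\nu(p^\pm)$ by $\kappa_\nu$. Thus one framing operator acts on each leg, and the rest is integral apart from quantum numbers in the denominators.

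We prove the corresponding statement for five weights with $\ep_1+\cdots+\ep_5=0$. Let $\vec\mu=(\mu^1,\dots,\mu^5)$ be partitions with $n\geq1$ parts in all. To a part $d$ of $\mu^a$ attach the number $\ep_a/d$, and call these numbers $z_1,\dots,z_n$. Put $\Gamma_\ep(z)=\prod_a\Gamma(1+\ep_a/z)$ and
\begin{align*}
G_{\vec\mu}&=\frac{(\ep_1\cdots\ep_5)^{n-1}}{|\Aut\vec\mu|\prod_i\Gamma_\ep(z_i)}
\sum_{g\ge0}\lambda^{2g-2+n}\int_{\Mbar_{g,n}}\frac{\Lambda_g^\vee(\ep_1)\cdots\Lambda_g^\vee(\ep_5)}{\prod_i(z_i-\psi_i)},\\
G^\bullet&=\exp\sum_{\vec\mu}G_{\vec\mu}\,p^1_{\mu^1}\cdots p^5_{\mu^5}.
\end{align*}
The two unstable integrals are $z_1$ and $1/(z_1+z_2)$. Write $q^\alpha=e^{\lambda\alpha}$ and $[\alpha]=q^{\alpha/2}-q^{-\alpha/2}$, and let
$$R=\bZ\big[q^{\pm\ep_1/2},\dots,q^{\pm\ep_5/2}\big]\Big[\frac1{[k\ep_i+l\ep_j]}: k\ge1,\ l\ge0,\ i\neq j\Big].$$

\begin{Theorem}\label{thm:main}
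There are unique invertible operators $U_{ij}$, $i\ne j$, on symmetric functions, preserving the degree and fixing $1$, such that the restriction of $G^\bullet$ to the variables $p^i,p^j$ is
\begin{equation}\label{eq:two}
(U_{ij}\otimes U_{ji})\exp\sum_{k\ge1}\frac{[k(\ep_i+\ep_j)]}{k}\Big(p_k^i+p_k^j+p_k^ip_k^j\prod_{a\ne i,j}[k\ep_a]\Big).
\end{equation}
For any choice of indices $j(i)\ne i$ we have
\begin{equation}\label{eq:five}
G^\bullet=\sum_{\nu^1,\dots,\nu^5}\cW_{\nu^1,\dots,\nu^5}\prod_{i=1}^5\big(U_{i,j(i)}s_{\nu^i}\big)(p^i),
\qquad \cW_{\nu^1,\dots,\nu^5}\in R.
\end{equation}
\end{Theorem}

Zhou's integrals are the case $\ep_4=-\ep_5=\sqrt{-1}$ of (\ref{eq:two}). For three partitions, Theorem \ref{thm:three} evaluates the series as a sum over reverse plane partitions.

The framing operators drop out when vertices are glued. This gives the following application.

\begin{Theorem}\label{thm:GV}
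Let a torus act on a smooth quasi-projective fivefold, preserving a holomorphic volume form. Assume that the fixed points are isolated and that the weights at each of them are pairwise linearly independent. Then the equivariant Gromov--Witten invariants satisfy
$$\sum_{g\ge0}\lambda^{2g-2}\mathrm{GW}_{g,\beta}=\sum_{k|\beta}\frac1k\,\Omega_{\beta/k}(q^k),\qquad\beta\neq0.$$
Here each $\Omega_\beta$ is a Laurent polynomial over $\bZ$ in the square roots of the characters, divided by a product of factors $[\alpha]$. Each $\alpha$ is a nonzero integer combination of two weights at one fixed point.
\end{Theorem}

The hypothesis is the GKM condition. It holds for every toric Calabi--Yau fivefold with its Calabi--Yau torus. Theorem \ref{thm:GV} proves Conjecture A of Schuler \cite{Sch}, which goes back to Brini and Schuler \cite{BS}, for all such actions. It also restricts the poles further than the conjecture does.

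Schuler proved his conjecture when every fixed point has two opposite weights and the curves avoid these two directions. In that case Mumford's relation leaves three Hodge classes and three partitions. For general weights, Giacchetto, Pandharipande and Schuler \cite{GPS} conjectured formulas for $|\mu^a|\le1$, and Holmes and Schuler \cite{HS} gave numerical evidence. We do not treat actions that violate the GKM condition, where denominators $2$ are expected. We also have no closed expression for $U_{ij}$, or for $\cW$ with four or five nonempty partitions.

The proof starts from the fivefold $\cO(-1)^2\oplus\cO^2\to\bP^1$. Its singularity at the conifold point is governed by Calabi--Yau \emph{triple} Hodge integrals. From this we obtain a flop identity and linear relations that lower the number of legs. Related gap properties appear in \cite{DLYZ,CGYZ,Gap}, and flops of the topological vertex in \cite{KM}. Our formulas have counterparts in $K$-theoretic sheaf counting: the two-leg formula of \cite{KOO}, the box-counting vertex of \cite{PT,NO}, and the difference equations of \cite{Ok}. These guided the argument, but we use no result from that theory.

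Section \ref{sec:pre} fixes notation. Sections \ref{sec:gap} and \ref{sec:con} study the conifold point. We prove (\ref{eq:two}) in Section \ref{sec:two}, and show in Section \ref{sec:rat} that the $\cW$ are rational functions. Section \ref{sec:three} treats three partitions. Section \ref{sec:int} determines the denominators and completes both proofs. Section \ref{sec:ex} contains examples.

\section{Preliminaries}\label{sec:pre}

\subsection{Partitions and symmetric functions}
The symbols $z_\mu$, $\chi_\nu(\mu)$, $p_\mu$, $s_\nu$ are those of \cite{Mac}, and $\kappa_\nu=\sum_i\nu_i(\nu_i-2i+1)$. Let $L=\bC((\lambda))$ and $\cF=L[p_1,p_2,\dots]$, with completion $\widehat\cF$, degree operator $D$ and vacuum $\vac=1$. For a subring $A\subset L$, let $\cF_A$ be the $A$-span of the Schur functions.

We view $G^\bullet$ as a tensor with five \emph{legs}. A \emph{covector} is a finite linear combination of coefficient functionals. Applying a covector to some legs gives a \emph{slice} on the others. The variables of any leg that is not mentioned are set to zero.

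\subsection{Coefficients}
Unless stated otherwise, $\ep_1,\dots,\ep_4$ are complex numbers, algebraically independent over $\bQ$. Let $M=\sum\bZ\ep_a$ and $\cA=\bZ[q^{\alpha/2}:\alpha\in M]$. Let $K\subset L$ be the fraction field of $\cA$. An irreducible element of $\cA$ is \emph{cyclotomic of direction $\alpha$} if it divides $[\alpha']$ for some nonzero $\alpha'\in M\cap\bQ\alpha$.

Let $f^{(k)}$ be obtained from $f$ by raising all monomials to the $k$-th power and replacing $p_j$ by $p_{jk}$. Put $\Exp f=\exp\sum_kf^{(k)}/k$, and let $\bar f$ be $f$ with its monomials inverted. For a Laurent polynomial $\sum n_xx$ without constant term, $\Exp$ means $\prod(1-x)^{-n_x}$.

Inverting in $\cA$ all $[k\alpha]$, for $k\ge1$ and $\alpha$ in a given set, produces a torsion-free ring $A$ with commuting Frobenius lifts $f\mapsto f^{(p)}$. It is therefore a $\lambda$-ring \cite{Wil}. So $\Exp$, its inverse, and plethystic substitutions preserve integrality over $A$.

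\subsection{Localization}
Let an invariant $\bP^1$ have weights $(t,n_1,\dots,n_4)$ and $(-t,n_1',\dots,n_4')$ at its two ends, with $n_b\equiv n_b'$ modulo $\bZ t$. The edge factor of \cite{GP} for a cover of degree $d$ is
$$\frac{(-1)^dd^3}{t^4\,d!^2}\prod_b\frac{\Gamma(dn_b'/t)}{\Gamma(1+dn_b/t)}.$$
By the reflection formula, the disconnected Gromov--Witten series is obtained by placing $G^\bullet$ at each fixed point and contracting along the edges with
\begin{equation}\label{eq:pair}
\langle p_\mu,p_\nu\rangle=\delta_{\mu\nu}|\Aut\mu|\prod_{d\in\mu}\frac{(-1)^dd^3}{t^4}\prod_b\frac{\pi}{\sin(\pi dn_b/t)}.
\end{equation}
Since $\sum n_b=-t$, this pairing depends only on $t$ and on the $n_b$ modulo $\bZ t$.

\begin{lemma}\label{lm:inj}
A covector on legs other than $i$ is determined by its slice on leg $i$.
\end{lemma}

\begin{proof}
Suppose the slice vanishes. Choose a monomial of the covector with the largest number $m$ of parts, and let $z_1,\dots,z_m$ be its arguments. Consider the terms of the slice with $m$ parts on leg $i$, with arguments $z_1',\dots,z_m'$. Apart from the factors $\Gamma_\ep(z_k')$, each coefficient of $\lambda$ is a rational function of the $z_k'$. It vanishes on a Zariski dense set, hence identically. Poles at $z_k'=-z_k$ arise only from the unstable two-point term. The iterated residue there is a nonzero multiple of the coefficient of the chosen monomial, which must therefore be zero.
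\end{proof}

\subsection{Mahler measure}
For a nonzero Laurent polynomial $F$, let $m(F)$ be the average of $\log|F|$ over the unit torus. We use two theorems.

If $F$ has integer coefficients, then $m(F)=0$ if and only if $F$ is, up to sign, a monomial times a product of cyclotomic polynomials in monomials \cite{Boy}.

If the length of the shortest nonzero integer vector orthogonal to $r\in\bZ^n$ tends to infinity, then $m(F(x^{r_1},\dots,x^{r_n}))$ tends to $m(F)$ \cite{Law}.

\section{A Gap Property of Triple Hodge Integrals}\label{sec:gap}

Let $w_1+w_2+w_3=0$, with $w_1/w_3$ transcendental. Let $\bq(\psi)=-\sigma\psi+\mathbf t(\psi)$, where $\sigma\ne0$ and $\mathbf t=O(\psi^2)$. For $2g-2+n>0$ put
\begin{equation}\label{eq:br}
\langle f_1,\dots,f_n\rangle_g^{\bq}=\sum_{m\ge0}\frac{\sigma^{2-2g-n-m}}{m!}\int_{\Mbar_{g,n+m}}\prod_a\frac{\Lambda_g^\vee(w_a)}{w_a^g}\prod_{i\le n}f_i(\psi_i)\prod_{i>n}\mathbf t(\psi_i).
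\end{equation}
In the unstable cases put
\begin{equation}\label{eq:unst}
\Big\langle\frac1{z-\psi}\Big\rangle_0^{\bq}=\bq(-z),\qquad\Big\langle\frac1{z-\psi},f\Big\rangle_0^{\bq}=f(-z).
\end{equation}
By the dilaton equation, adding to $\bq$ a series $\delta$ with $\delta(0)=0$ amounts to summing over $m$ extra insertions of $\delta$ with weight $1/m!$. We are interested in $\bq_0=-\psi/(w_3-\psi)$.

On $\bP^1$ with coordinate $Y$, choose $\rho$ with $\rho^2=-w_1w_2/w_3$ and put
$$x=-w_1\log Y-w_2\log(1-Y),\qquad y=-\frac Y\rho,\qquad\xi=-\frac{\rho}{w_3Y+w_1}.$$
The functions $X_a=e^{-x/w_a}$, $a=1,2,3$, are local coordinates at $0,1,\infty$. Let $c_{a,d}$ be the coefficient of $X_a^d$ in $\xi$. Since $\xi\,dx=\rho\,dY/(Y(1-Y))$, we have
$$c_{1,d}=-\frac{\rho}{w_1\,d!}\prod_{j=1}^d\Big(\frac{dw_2}{w_1}+j\Big),$$
and by symmetry no $c_{a,d}$ vanishes. Define
$$\sZ=\exp\sum_{g\ge0,\,n\ge1}\frac{\hbar^{2g-2+n}}{n!}\langle\mathbf p,\dots,\mathbf p\rangle_g^{\bq_0},\qquad\mathbf p=\sum_{a,d}\frac{c_{a,d}\,p_d^a}{1-d\psi/w_a}.$$
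Expand $\sZ=\sum s_\nu(p^1)s_{\nu'}(p^2)\sZ_{\nu\nu'}(p^3)$ over pairs of partitions, and put $g_{\nu\nu'}(\hbar)=\sZ_{\nu\nu'}(0)$.

\begin{proposition}\label{pr:gap}
{\rm(a)} The coefficient of $p^3_\mu$ in $\sZ_{\nu\nu'}/\sZ_{\emptyset\emptyset}$ lies in $g_{\nu\nu'}\hbar^{|\mu|}\bC[\hbar^{-1}]$. Its coefficient in $\log\sZ_{\emptyset\emptyset}$ lies in $\hbar^{|\mu|}\bC[\hbar^{-1}]$.

{\rm(b)} For $d\ge2$, the ratio $g_{(d)\emptyset}/g_{(1^d)\emptyset}$ is not a rational function of $\hbar$.
\end{proposition}

\begin{proof}
(a) Let $\omega_{g,n}$ be the differentials of topological recursion for $\omega_{0,1}=y\,dx$ and $\omega_{0,2}=dY_1dY_2/(Y_1-Y_2)^2$. Signs are chosen so that $\omega_{0,1}$ enters the quadratic loop equation like the other $\omega_{g,n}$. By \cite{Eyn,DOSS} they are intersection numbers of a Givental class, whose $R$-matrix and dilaton shift are the Laplace transforms of $d\xi$ and $dy$.

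The first transform is proportional to $\Gamma(w_1/z)\Gamma(w_2/z)/\Gamma(-w_3/z)$. By Stirling's and Mumford's formulas \cite{Mum}, it gives the Hodge class in (\ref{eq:br}). Also, $e^{-x/z}(y+\bq_0(z)\xi)\,dx$ is the differential of $e^{-x/z}$ times an affine function of $Y$, so the shift is $\bq_0$. Hence
$$\omega_{g,n}=\sum_k\langle\psi^{k_1},\dots,\psi^{k_n}\rangle_g^{\bq_0}\prod_id\big((-d/dx)^{k_i}\xi(Y_i)\big).$$
Thus $\log\sZ$ collects the regular parts of the expansions of the $\omega_{g,n}$ at the three punctures, with $d(X_a^d)$ replaced by $p^a_d$. This includes the unstable terms. For $\omega_{0,1}$, take the residue of the exact form above at $z=-w_a/d$. For $\omega_{0,2}$, note that $(\partial_{x_1}+\partial_{x_2})\log(Y_1-Y_2)+\xi(Y_1)\xi(Y_2)$ is constant.

For $I\subset\{1,\dots,n\}$ put
$$T_I=\sum_{g\geq0,\,m\ge1}\frac{\hbar^{2g-2+m+|I|}}{m!}\int_{x-u/2}^{x+u/2}\!\!\cdots\int_{x-u/2}^{x+u/2}\omega_{g,m+|I|}(\cdot,\dots,\cdot,Y_I),$$
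with $dx_1dx_2/(x_1-x_2)^2$ subtracted from $\omega_{0,2}$ if $I=\emptyset$. Consider the form $u^{-1}e^{T_\emptyset}\sum\prod_jT_{I_j}\,dx$, summed over the set partitions $\{I_j\}$ of $\{1,\dots,n\}$. Its coefficients in $u$ and $\hbar$ are rational. The higher loop equations \cite[Proposition 5.5]{ABDKS} state that their polar parts at the zero of $dx$ are odd under the local involution. So there is no residue at that point, and the integrals over three circles enclosing the punctures and the $Y_i$ add up to zero.

Let $\varsigma(v)=2\sinh(v/2)$. In the coordinate $X_a$, the subtraction in $\omega_{0,2}$ turns $u^{-1}$ into $1/(w_a\varsigma(u/w_a))$. Expanding in $|X_a(Y_i)|<|X_a|$, we obtain
\begin{equation}\label{eq:W}
\sum_{a=1}^3e^{uy_a/\hbar}\,\cE^a(-u/w_a)\,\sZ=0.
\end{equation}
Here $y_a$ is the constant term of $y$ in $X_a$, and $\cE^a$ is the operator
$$\cE(v)=\frac1{\varsigma(v)}[X^0]\exp\Big(\sum_k\frac{\varsigma(kv)}kp_kX^{-k}\Big)\exp\Big(\sum_k\varsigma(kv)X^k\frac{\partial}{\partial p_k}\Big)$$
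in the variables $p^a$. Because $y$ has a simple pole at $\infty$, the variable $p_1^3$ in $\cE^3$ is replaced by $p_1^3+c/\hbar$ with $c\ne0$.

It is standard that $\cE(v)s_\nu=\sum_ie^{v(\nu_i-i+1/2)}s_\nu$. By (\ref{eq:W}), $\sZ_{\nu\nu'}$ is a joint eigenfunction of the coefficients $\cE_1,\cE_2,\dots$ of $\cE^3(v)$, with eigenvalues in $\bC[\hbar^{-1}]$. By Kerov and Olshanski \cite{KO}, normalized characters are polynomials in the eigenvalues of the $\cE_k$. That is, there is a polynomial $f_\mu$ with
$$p_1^{|\mu|}\prod_i\frac\partial{\partial p_{\mu_i}}F=f_\mu(\cE_1,\cE_2,\dots)F\qquad\text{on }p_2=p_3=\cdots=0$$
for every Schur function $F$. This is then an identity of differential operators. Applying it to $\sZ_{\nu\nu'}$ at $p_1=c/\hbar$ shows that the coefficient of $p^3_\mu$ in $\sZ_{\nu\nu'}$ lies in $g_{\nu\nu'}\hbar^{|\mu|}\bC[\hbar^{-1}]$. Since $g_{\emptyset\emptyset}=1$, both claims follow.

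(b) By homogeneity take $w_3=1$. Put $b=-\hbar\rho/w_1^2$ and $\tilde p_d=(w_2/w_1)^dp^1_d$. The coefficient of $b^{2g-2+l(\mu)}\tilde p_\mu$ in $\log\sZ$ lies in $\bQ(w_1)$. It is regular at $w_1=0$, with value
$$\frac1{|\Aut\mu|}\prod_i\frac{\mu_i^{\mu_i}}{\mu_i!}\int_{\Mbar_{g,l(\mu)}}\frac{\Lambda_g^\vee(1)}{\prod_i(1-\mu_i\psi_i)}.$$
By the ELSV formula \cite{ELSV} and the character formula for Hurwitz numbers, the restriction of $\sZ$ to $p^1$ becomes $\sum_\nu b^{-|\nu|}e^{b\kappa_\nu/2}s_\nu(\tilde p)\dim\nu/|\nu|!$. So our ratio becomes $e^{bd(d-1)}$. If it were rational at one transcendental $w_1$, its large Hankel minors would vanish identically in $w_1$. Then $e^{bd(d-1)}$ would be rational, which is false.
\end{proof}

\section{The Resolved Conifold}\label{sec:con}

\subsection{Givental's formula}
Consider $\cO(-1)^2\oplus\cO^2\to\bP^1$. Its fixed points $v_i$, $i=1,2$, have weights
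$$(a_i-a_{3-i},\ b_1-a_i,\ b_2-a_i,\ \ep_4,\ \ep_5),$$
where $w:=b_1+b_2-a_1-a_2=-\ep_4-\ep_5$. Let $\ell_{ij}$ be the leg of weight $b_j-a_i$. The flop has fixed points $v_j'$ with weights $(b_{3-j}-b_j,b_j-a_1,b_j-a_2,\ep_4,\ep_5)$, and there $\ell_{ij}$ is attached to $v_j'$. Define
$$A(Q)=\langle G^\bullet(v_1),Q^DG^\bullet(v_2)\rangle/\cZ(Q),$$
where $\cZ(Q)$ is the numerator with all eight outer legs empty. Define $A'$ likewise for the flop.

Let $H$ be the equivariant class with $H|_{v_i}=a_i$, and let $C=(b_1-H)(b_2-H)$. The Poincar\'e pairing has $(C,1)=0$, $(C,H)=1/\ep_4\ep_5$ and $(C,C)=-w/\ep_4\ep_5$. The quantum differential equation is
\begin{equation}\label{eq:qde}
zQ\partial_QS=HS+\frac{Q}{1-Q}\,\ep_4\ep_5(S,C)\,C.
\end{equation}
By the genus zero mirror theorem, the solution $S_i(z)$ attached to the point class of $v_i$ is determined by
\begin{equation}\label{eq:I}
\frac{(S_i(z),1)}{\Gamma_{\ep(v_i)}(z)}=\frac1{\Gamma(1+\frac{\ep_4}z)\Gamma(1+\frac{\ep_5}z)}\sum_{s\in a_i/z+\bZ}\frac{Q^s}{\prod_k\Gamma(1+s-\frac{a_k}z)\Gamma(1-s+\frac{b_k}z)}.
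\end{equation}

For classes $f_i$ and numbers $z_i$, consider the ancestor invariants with insertions $f_i/(z_i-\bar\psi_i)$, weighted by $\lambda^{2g-2+n}$. The unstable ones are $z_1(f_1,1)$ and $(f_1,f_2)/(z_1+z_2)$. Let $\cC(f_1,\dots,f_n)$ be the disconnected version, summed over set partitions and all genera. We use localization and the descendant--ancestor relation \cite{KoMa}. They show that a coefficient of $A$, multiplied by its automorphism factor and by $Q^{a_i/z}$ for each argument $z$ at $v_i$, is the value of $\cC$ on the solutions $S_i(z)/\Gamma_{\ep(v_i)}(z)$.

The mirror of (\ref{eq:qde}) is the integral of $e^{W/z}$ over the torus $x_1x_2=Qx_3x_4$, where
$$W=x_1+x_2+x_3+x_4+a_1\log x_1+a_2\log x_2-b_1\log x_3-b_2\log x_4.$$
Its two critical points $c$ correspond to the roots of $\prod_k(H-a_k)=Q\prod_k(H-b_k)$. Put
$$\Delta_x(z)=\exp\sum_{k\geq1}\frac{B_{2k}}{2k(2k-1)}\Big(-\frac zx\Big)^{2k-1}.$$
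Let $e^{u_c/z}R_c(z)$ be the formal solution of (\ref{eq:qde}) whose pairing with $1$ is the stationary phase expansion at $c$ times $\Delta_{\ep_4}\Delta_{\ep_5}$, scaled so that $(R_c(0),R_c(0))=1$. As $Q\to0$ the integral splits into Gamma integrals. So $R_c$ has the classical limit $\prod_a\Delta_{\ep_a}$ required in Givental's formula \cite{Giv,Zon}.

That formula writes each stable ancestor invariant as a finite sum over stable graphs with vertices labelled by $c$. A leg with insertion $f$ carries $(R_c(-\psi),f)$. An edge carries
$$E_{cc'}(\psi,\psi')=\frac{\delta_{cc'}-(R_c(-\psi),R_{c'}(-\psi'))}{\psi+\psi'}.$$
A vertex is evaluated by (\ref{eq:br}) without Hodge classes, with $\bq=-\psi(R_c(-\psi),1)$. By Mumford's formula we may divide $R_c$ by $\Delta_x$ if we insert $x^{-g}\Lambda_g^\vee(x)$ at the vertices labelled $c$.

\begin{lemma}\label{lm:anc}
The stable ancestor invariants with insertions $1$ and $H$ are polynomials in $1/(1-Q)$. They equal those of the flop at $1/Q$.
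\end{lemma}

\begin{proof}
The graph sum is symmetric in the critical points, so it is rational in $Q$. The flop has the same pairing, differential equation and mirror. This gives the second claim and regularity at $\infty$. Poles can occur only at $Q=1$ or at the two points where the critical points collide. These two points move with the weights. But after multiplication by $\ep_4\ep_5$, the part of positive degree is a polynomial of bounded degree in the weights, because the moduli spaces are proper. It is therefore a linear combination of the same series for finitely many other weights, and so it has no moving poles.
\end{proof}

\subsection{The conifold point}
Put $\eta=1-Q$, and apply Section \ref{sec:gap} with $(w_1,w_2,w_3)=(\ep_4,\ep_5,w)$. For $w/z\notin\bQ$, equation (\ref{eq:qde}) has a solution holomorphic at $\eta=0$, and a solution
$$\Phi(z)=\eta^{w/z}\Big(\rho C+\sum_{k\ge1}\Phi_k(z)\eta^k\Big).$$
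The Frobenius recursion shows that $\Phi_k$ is rational in $z$ and vanishes at $\infty$. Its poles are $z=0$ and simple poles at $-w/j$ for $j\le k$. Put $t_0=\rho\log Q/\ep_4\ep_5$.

\begin{proposition}\label{pr:loc}
Let $f_i$ solve (\ref{eq:qde}) at $z=z_i$, where $w/z_i\notin\bQ$ and $z_i+z_j\ne0$. Suppose that some $f_i$ are holomorphic at $\eta=0$, and that the others are $\Phi(\ep_4/d)$, $d\in\mu$, and $\Phi(\ep_5/d)$, $d\in\mu'$. Then
$$\cC(f_1,\dots,f_n)=c_{\mu\mu'}\,\eta^{w(|\mu|/\ep_4+|\mu'|/\ep_5)}\sum_{\nu,\nu'}\chi_\nu(\mu)\chi_{\nu'}(\mu')\,g_{\nu\nu'}(\lambda/t_0)\,r_{\nu\nu'}.$$
Here $c_{\mu\mu'}$ is a nonzero constant, and $r_{\nu\nu'}\in\bC[[\eta]]((\lambda))$ depends only on $\nu,\nu'$ and the holomorphic insertions.
\end{proposition}

\begin{proof}
One critical point stays finite and nondegenerate at $\eta=0$, and its $R_c$ is regular there. Call the other one, and the vertices it labels, \emph{special}, and denote it by $*$. To find it, substitute
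$$x_3=(\sqrt\eta\,s_1-1)x_2,\qquad x_4=(\sqrt\eta\,s_2-1)x_2,\qquad r=x_1+\cdots+x_4.$$
Up to a constant,
$$W=w\log\eta+r-w\log r+w\log(1-s_1s_2)+O(\sqrt\eta),$$
and the volume form is $\eta\,d\log r\,ds_1ds_2\,(1+O(\sqrt\eta))$. At $r=w$, $s_1=s_2=0$, the $r$-integral gives $\Delta_w$ and the $s$-integral gives $w/(w+z)$. On the other hand, $(\Phi,1)$ begins with a constant times $\eta^{1+w/z}/(w+z)$. Hence, after a choice of sign and of the constant in $u_*$,
$$e^{u_*/z}R_*=\Delta_{\ep_4}\Delta_{\ep_5}\Delta_w\,\Phi,\qquad u_*=w\log\eta+O(\eta).$$
We replace $R_*$ by $P=e^{-u_*/z}\Phi$, so that special vertices are evaluated exactly by (\ref{eq:br}). As $P$ is regular at $z=0$,
$$P(-\psi)=\rho C+\sum_{j\ge1}\frac{P_j}{w/j-\psi},\qquad P_j=O(\eta^j).$$

Call a sum $\sum_jO(\eta^j)/(w/j-\psi)$ \emph{admissible}. Partial fractions and the orthogonality of the $R_c$ give the following three facts.

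First, edges are admissible at their special ends:
\begin{align*}
E_{**}&=-\sum_{j,k}\frac{(P_j,P_k)}{(w/j+w/k)(w/j-\psi)(w/k-\psi')},\\
E_{*c}&=-\sum_j\frac{(P_j,R_c(-\psi'))}{(w/j-\psi)(w/j+\psi')}\qquad(c\neq*).
\end{align*}

Second, for holomorphic $f_i$ the leg $(P(-\psi),f_i)/(z_i-\psi)$ is admissible. Indeed, $(\Phi(-z_i),f_i)$ is constant in $Q$ and has exponent $-w/z_i\notin\bZ$, so it vanishes.

Third, letting $z\to\infty$ in $zQ\partial_Q(\Phi,1)=(\Phi,H)$ gives $\sum_j(P_j,1)=t_0$. So the special vertices have $\bq=t_0\bq_0+\delta$, where $\delta$ is admissible and $O(\eta^2)$. We expand in $\delta$; this converges $\eta$-adically in each genus. The special vertices then become the brackets for $\bq_0$, with $\hbar=\lambda/t_0$.

It remains to treat the legs $\Phi(z)=e^{u_*/z}P(z)$. For either label $c$,
$$\frac{(P(z),R_c(-\psi))}{z-\psi}=\frac{\delta_{*c}}{z-\psi}+E_{*c}(-z,\psi).$$
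So such a leg may be replaced by $e^{u_*/z}/(z-\psi)$ at a special vertex, if that vertex is allowed to be unstable as in (\ref{eq:unst}). The same rule reproduces the unstable terms of $\cC$.

Now group together the vertices that carry these legs. Their joint value is a constant times $\sum\chi_\nu(\mu)\chi_{\nu'}(\mu')\sZ_{\nu\nu'}/\sZ_{\emptyset\emptyset}$, differentiated in $p^3$ once for each admissible insertion. Every other special vertex is a term of a derivative of $\log\sZ_{\emptyset\emptyset}$. By Proposition \ref{pr:gap}(a), once $g_{\nu\nu'}$ is factored out, a derivative in $p^3_j$ costs at most $\eta^{-j}$. The admissible coefficient supplies $\eta^j$. This proves the proposition.
\end{proof}

\subsection{The flop}

\begin{proposition}\label{pr:flop}
We have $\cZ(Q)=\Exp\big(Q/[\ep_4][\ep_5]\big)$. A coefficient of $A$ that involves only the legs $\ell_{ij}$, with total degree $n$, is a polynomial in $Q$ and satisfies $A(Q)=Q^nA'(1/Q)$.
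\end{proposition}

\begin{proof}
For $z=(b_j-a_i)/d$ the sum (\ref{eq:I}) is finite, and it equals the corresponding sum for $v_j'$. So $A(Q)=Q^nA'(1/Q)$ by Lemma \ref{lm:anc}. There is no pole at $Q=1$, by Proposition \ref{pr:loc} with $\mu=\mu'=\emptyset$.

Let $F_g$ be the genus $g$ part of $\log\cZ$. For $g\geq2$, the preceding proof shows that $F_g-t_0^{2-2g}\langle\,\rangle_g^{\bq_0}$ is regular at $Q=1$. By Lemma \ref{lm:anc} and $F_g(0)=0$, the series $F_g$ depends only on $\ep_4$ and $\ep_5$. The same holds for $g\le1$. Indeed, $F_g$ then has degree at most one in the $a_i,b_j$, is symmetric in each pair, and is invariant under a common translation. So it involves them only through $w$. We may thus take $a_1=a_2=0$ and $(b_1,b_2)=(-\ep_4,-\ep_5)$. In this case the formula is \cite[Theorem A1]{BS}.
\end{proof}

\subsection{Linear relations}
Fix $d_4,d_5\ge0$, and view $A$ as a matrix with entries in $L[[Q]]$. A \emph{row} is a covector on the legs $\ell_{ij}$. A \emph{column} is a covector on the four legs of weights $\ep_4,\ep_5$, of total degrees $d_4,d_5$. Let $r$ be the dimension of the space of columns. A column is \emph{split} if it has positive degree at both $v_1$ and $v_2$.

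\begin{proposition}\label{pr:rel}
{\rm(a)} The rows on $\ell_{11}$ alone have rank $r$, and so do those on $\ell_{22}$.

{\rm(b)} Every row is a combination, with coefficients in $L(Q)$, of any $r$ rows that are independent over $L((Q))$.

{\rm(c)} Let $f\in\widehat\cF$. Suppose that the vector $\langle G^\bullet(v_1),Q^Df\rangle$ on $\ell_{11}$ satisfies all relations over $L[Q]$ among the rows on $\ell_{11}$. Then $f$ is the slice of $G^\bullet(v_2)$ by a column supported at $v_2$.

{\rm(d)} If $d_4+d_5\ge2$, an $L[Q]$-combination of rows that vanishes on the split columns vanishes on all columns.
\end{proposition}

\begin{proof}
(a) On $\ell_{11}$, a combination of columns has the form $\sum_\gamma\langle\gamma G^\bullet(v_1),Q^Df_\gamma\rangle$. Here $\gamma$ runs over basis covectors on the legs $4,5$ of $v_1$, and $f_\gamma\in\widehat\cF((Q))$. The coefficient of each power of $Q$ is a slice of $G^\bullet(v_1)$. If the sum vanishes, Lemma \ref{lm:inj} gives $f_\gamma=0$. The same lemma at $v_2$ shows that the combination is trivial. The case of $\ell_{22}$ is symmetric.

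(b) Change the basis of columns by inserting the constant classes $1,H$ in place of $S_1(z),S_2(z)$. By Lemma \ref{lm:anc}, each $r\times r$ minor $N$ then lies in $\eta^k\bC[\eta^{-1}]((\lambda))$ for some $k$. By Proposition \ref{pr:loc}, there is a single nonzero $\delta\in\bC((\eta))((\lambda))$ such that every $N$ lies in $\delta\,\bC[[\eta]]((\lambda))$.

Splitting a logarithm into its polar and regular parts, write $\delta=\lambda^i\eta^j\delta_-\delta_+$. Here $\delta_-\in1+\lambda\bC[\eta^{-1}][[\lambda]]$, and $\delta_+$ is a unit of $\bC[[\eta,\lambda]]$. The exponents of $\eta$ in $N/\delta_-$ lie between $j$ and $k$. So $N/\delta_-\in L[\eta^{\pm1}]$, and Cramer's rule gives (b).

(c) By (a) and (b), the vector is an $L((Q))$-combination of columns. Apply the argument of (a) to the difference.

(d) Fix the arguments $z_1,\dots,z_n$ of a column, and first let $n\ge2$. Each coefficient of $\lambda$ in our combination is an $n$-linear form, rational in $Q$. It kills all tensors $\bigotimes_kS_{i_k}(z_k)$ except perhaps the two with $i_1=\cdots=i_n$. The space of tensors of solutions that it kills is invariant under monodromy. So the annihilator of this space is an invariant subspace of the span of two decomposable dual tensors.

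The monodromy at $0$ has different eigenvalues on these two, because $(a_1-a_2)\sum z_k^{-1}\notin\bZ$. A nonzero annihilator therefore contains one of them. Its images under powers of the monodromy at $1$ are decomposable and lie in the same span, so they occupy at most two lines. As $e^{2\pi\sqrt{-1}w/z_1}$ is not a root of unity, its first factor is an eigenvector of both monodromies. But the hypergeometric equation (\ref{eq:qde}) is irreducible, since $(b_j-a_i)/z_1\notin\bZ$. So the form is zero.

There remains a single part $d\ge2$, say with $d_5=0$. By what we have just proved, $\sum_\nu\chi_\nu(\mu)g_{\nu\emptyset}r_{\nu\emptyset}=0$ for all $\mu\ne(d)$. Hence $g_{\nu\emptyset}r_{\nu\emptyset}=\chi_\nu((d))\,c$, with $c$ independent of $\nu$. If $c\ne0$, compare components of equal degree in $(t_0,\lambda)$ for $\nu=(d)$ and $\nu=(1^d)$. This shows that $g_{(d)\emptyset}/g_{(1^d)\emptyset}$ is rational, contrary to Proposition \ref{pr:gap}(b). So $c=0$ and the form kills $\Phi$. By irreducibility it is zero.
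\end{proof}

We will use (d) as follows. Suppose that some rows have entries in $K[[Q]]$ on a spanning set of split columns. Expand the coefficients of a relation among them in a basis of $L$ over $K$. By (d), each component is again a relation. Thus \emph{the relations among these rows are defined over $K[Q]$}.

\section{Two Partitions}\label{sec:two}

Let $h=(h_0,\dots,h_3)$ have sum zero, and let $t,h_1,h_2,h_3$ be a basis of $M$. From now on $\{a,b,c,d\}=\{0,1,2,3\}$ and $\Pi=[h_0][h_1][h_2][h_3]$. Consider the vertex with weights $(t,h_a-t,h_b,h_c,h_d)$. By (\ref{eq:pair}), its first two legs define an operator $V_a(t):\cF\to\widehat\cF$. It can be composed on the right with any $V_e(t-h_a)$, and in such products we omit $t$. Put $V_a[Y]=Y^DV_aY^{-D}$. Let $V_a^\gamma$ be the same operator with a covector $\gamma$ of degree $n$ applied to the leg of weight $h_c$.

The product $V_aV_c$ is the fivefold of Section \ref{sec:con}, with $(a_1,a_2,b_1,b_2)=(0,t-h_a,t,h_c)$. Its flop is $V_cV_a$. With $\cZ_{ac}(Q)=\Exp(Q[h_a][h_c]/\Pi)$, Proposition \ref{pr:flop} reads
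\begin{equation}\label{eq:flop}
\frac{V_a^\gamma[Y_1]\,V_c[Y_2]}{\cZ_{ac}(Y_2/Y_1)}=\Big(\frac{Y_2}{Y_1}\Big)^n\frac{V_c[Y_2]\,V_a^\gamma[Y_1]}{\cZ_{ac}(Y_1/Y_2)}.
\end{equation}
The matrix elements of both sides are Laurent polynomials, so (\ref{eq:flop}) may be used inside longer products.

For a Laurent polynomial $I$ define
$$\sV(I)=\exp\Big(\sum_k\frac{I^{(k)}}kp_k\Big)\exp\Big(-\sum_k\frac{\bar I^{(k)}}{\Pi^{(k)}}\frac\partial{\partial p_k}\Big).$$
These operators satisfy
\begin{equation}\label{eq:ope}
\sV(I)\sV(J)=\Exp(-\bar IJ/\Pi)\,\sV(I+J).
\end{equation}

\begin{proposition}\label{pr:two}
There are invertible degree-preserving operators $U(t;h)$ with
\begin{gather*}
V_a(t)=U(t;h)\,\sV([h_a])\,U(t-h_a;h)^{-1},\\
\langle U(-t;h)p_\mu,U(t;h)p_\nu\rangle=\delta_{\mu\nu}z_\mu\Big/\prod_i\Pi^{(\mu_i)}.
\end{gather*}
\end{proposition}

\begin{proof}
Let $|Y\rangle_a$ be $V_a[Y_1]\cdots V_a[Y_m]\vac$ divided by its vacuum component. Define ${}_b\langle Y'|$ in the same way. We claim that
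\begin{equation}\label{eq:cauchy}
{}_b\langle Y'|Y\rangle_a=\prod_{i,j}\cZ_{ab}(Y_i/Y_j')=\sum_\mu\frac{p_\mu(Y)p_\mu(1/Y')}{z_\mu}\prod_{k\in\mu}\frac{[kh_a][kh_b]}{\Pi^{(k)}}.
\end{equation}
The quotient of the first expression by the second has only terms of total degree $\ge0$ in $Y$. By (\ref{eq:flop}) with $n=0$, it does not change when every $V_b$ is moved past every $V_a$. So it has only terms of degree $\le0$. Its part of degree zero is $1$, which proves the claim.

For enough variables, the degree $n$ part of (\ref{eq:cauchy}) has rank equal to the number of partitions of $n$. So the coefficients of $|Y\rangle_a$ span that degree of $\cF$, and those of ${}_b\langle Y'|$ span its dual. Hence there is a unique isomorphism $U(t;h)$ with
$$|Y\rangle_a=U(t;h)\Exp\big([h_a](Y_1+\cdots+Y_m)p_1\big).$$
It does not depend on $m$ or $a$, as we see by pairing with vectors of a third index. Read backwards, ${}_b\langle Y'|$ is the vector $|1/Y'\rangle_b$ for the weight $-t$. So (\ref{eq:cauchy}) gives the second formula.

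The argument for (\ref{eq:cauchy}) also shows that ${}_c\langle Y'|V_a[1]|Y\rangle_b$ is the product of the factors $\cZ$ over all pairs of operators with different indices. By (\ref{eq:ope}) this is the first formula.
\end{proof}

For a vertex $\ep$ put $U_{ij}=U(\ep_i;h)$, where $h$ consists of $\ep_i+\ep_j$ and the three other weights. Proposition \ref{pr:two} is then formula (\ref{eq:two}).

\begin{lemma}\label{lm:span}
Let $A$ be $\cA$ with all $[kh_e]$ inverted. Take the slices of the exponential in (\ref{eq:two}) by covectors over $A$ of degree $<n$ on leg $j$. They are exactly the series $\varphi\Exp([\ep_i+\ep_j]p_1)$ with $\varphi\in\cF_A$ of degree $<n$. Their components of degree $n$ span the degree $n$ part of $\cF_A$.
\end{lemma}

\begin{proof}
The first claim holds because $\Pi$ and all $\Pi^{(k)}$ are units. The second holds because the homogeneous components of $\Exp([\ep_i+\ep_j]p_1)$ generate the ring $\cF_A$.
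\end{proof}

By induction on the degree, the lemma shows that (\ref{eq:two}) determines $U_{ij}$. It also shows that, apart from the factors $\Gamma_\ep$, the coefficients of $\lambda$ in $U_{ij}$ are universal rational functions of $\ep$. Their denominators are products of forms $k\ep_a+l\ep_b$ with $k,l\geq0$. So all our identities are compatible with substitutions of the weights.

\section{Rationality}\label{sec:rat}

A vector or covector is \emph{rational for $U$} if its coordinates with respect to the basis $Us_\nu$ lie in $K$. From now on we write the operators $V_a$ and $V_a^\gamma$ in the bases $U(\cdot\,;h)s_\nu$. Put $u=h_c$ and $t'=h_a-t$. Iterating (\ref{eq:flop}) gives, with $Y=Y_1+\cdots+Y_m$,
\begin{equation}\label{eq:move}
\frac{V_a^\gamma(t)\,\sV([u]Y)}{\prod_i\cZ_{ac}(Y_i)}=(Y_1\cdots Y_m)^n\frac{\sV([u]Y)\,V_a^\gamma(t-mu)}{\prod_i\cZ_{ac}(1/Y_i)}.
\end{equation}
The coefficients of $\sV([u]Y)\vac$ span $\cF_A$ in degrees $\le m$, with $A$ as in Lemma \ref{lm:span}. So (\ref{eq:move}) recovers the operator $V_a^\gamma(t)$ from the vectors $V_a^\gamma(t-mu)\vac$.

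\begin{lemma}\label{lm:rat}
The covectors $\gamma$ of degree $n$ for which $V_a^\gamma(t)\vac$ is rational span all covectors of degree $n$. For these $\gamma$ the operator $V_a^\gamma(t)$ is rational.
\end{lemma}

\begin{proof}
The first claim, for all $t$, implies the second. Indeed, by Lemma \ref{lm:inj} the covectors in question form a $K$-form $\Gamma(t)$ of the space of covectors. If $\gamma\in\Gamma(t-mu)$, then by (\ref{eq:move}) the operator $V_a^\gamma(t)$ is rational on degrees $\le m$. In particular $\Gamma(t-mu)\subset\Gamma(t)$, so the two $K$-forms are equal.

Let $n=1$, and put $A_m=\langle0|V_a^\gamma(t+mu)\vac$. By (\ref{eq:move}) at $t+mu$, the symmetric series
\begin{equation}\label{eq:n1}
\langle0|\sV([u]Y)V_a^\gamma(t)\vac\Big/\prod_i\cZ_{ac}(1/Y_i)
\end{equation}
has degree at most one in each $1/Y_i$, with top coefficient $A_m$. Hence it equals $\sum_kA_ke_k(1/Y_1,\dots,1/Y_m)$. The vertices defining $A_m$ and $A_{m+1}$ share the operator $U(u;(t+(m+1)u,t'-mu,h_b,h_d))$ on the leg $u$. So (\ref{eq:two}) gives
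\begin{equation}\label{eq:ratio}
A_{m+1}/A_m=[t'-mu]/[t+(m+1)u].
\end{equation}
As (\ref{eq:n1}) determines $V_a^\gamma(t)\vac$, this vector is rational when $A_0=1$.

Let $n\ge2$. Apply Proposition \ref{pr:rel} to $V_b(t+h_b)Q^DV_a(t)$, with $\ep_4=u$ and $(d_4,d_5)=(n,0)$. By induction the split columns are spanned by rational ones. So the relations among the rational rows on $\ell_{11}$ are defined over $K[Q]$. Let $\sigma:L\to K$ be $K$-linear, and apply it to the coordinates of $f=V_a^\gamma\vac$. Then $V_bQ^D\sigma(f)$ satisfies these relations. By Proposition \ref{pr:rel}(c), $\sigma(f)=V_a^{\gamma'}\vac$ for some $\gamma'$ of degree $n$. A finite-dimensional space that is stable under all such $\sigma$ is spanned by rational vectors.
\end{proof}

\begin{lemma}\label{lm:form}
The $K$-form $U(t;h)\cF_K$ depends only on $t$ and on $h$ modulo $\bZ t$.
\end{lemma}

\begin{proof}
Two congruent $h$ are joined by steps that add $t$ to one entry and subtract it from another. Each step compares $U_{ij}$ and $U_{ik}$ at one vertex. We show by induction on $n$ that these give the same $K$-form in degree $n$.

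Let $\gamma$ be a covector of degree $<n$ on leg $k$ whose slice on leg $i$ is rational for $U_{ij}$. By induction, the components of degree $<n$ of the slice are rational for $U_{ik}$. They determine the polynomial $\varphi$ of Lemma \ref{lm:span}, so the whole slice is rational for $U_{ik}$. By Lemmas \ref{lm:rat} and \ref{lm:span}, the components of degree $n$ of such slices span that degree over $L$. Two $K$-forms with a common spanning set are equal.
\end{proof}

So rationality has one meaning on each leg, and the pairing (\ref{eq:pair}) is rational.

\begin{proposition}\label{pr:rat}
All coefficients $\cW$ in (\ref{eq:five}) lie in $K$.
\end{proposition}

\begin{proof}
For at most three nonempty legs, this follows from (\ref{eq:two}) and the last two lemmas. We treat first the case in which leg $2$ is empty, and then the general case. In both we use induction on $d_4+d_5$, where $d_a=|\nu^a|$. If $d_4+d_5\le1$, one more leg is empty and the claim is known.

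Otherwise let our vertex be $v_1$ in Section \ref{sec:con}. Let its legs $1,2,3$ be $\ell_{11}$, $\ell_{12}$ and the compact curve. Take the rational rows on $\ell_{11}$ and $\ell_{22}$, and in the general case also on $\ell_{12}$. On rational split columns their entries lie in $K[[Q]]$, by induction. So by Proposition \ref{pr:rel}, each of these rows is a $K(Q)$-combination of rational rows on $\ell_{22}$ alone.

Now take a rational column supported at $v_1$. Its entries in the latter rows involve only vertices with at most three nonempty legs. So all its entries lie in $K[[Q]]$. By Lemma \ref{lm:span}, the rational rows on $\ell_{22}$ produce a spanning set of rational covectors on leg $3$ in each degree. The claim follows.
\end{proof}

\section{Three Partitions}\label{sec:three}

Put $q_e=q^{h_e}$ and $T=q^t$. Let $K_0=\bQ(q_0^{1/2},\dots,q_3^{1/2})$. We extend scalars from $K$ to $\widehat K=K_0((T^{1/2}))$.

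Label the boxes of a partition $\nu$ by $(i,j)$ with $i,j\ge0$, and order them row by row. A reverse plane partition $\pi$ of shape $\nu$ fills the boxes with nonnegative integers that weakly increase along rows and columns. Put
$$x_\square(\pi)=q_b^{-i}q_d^{-j}q_c^{\pi_\square},\qquad I_\pi=1-(1-q_b^{-1})(1-q_d^{-1})\sum_\square x_\square(\pi).$$
Let $I_\pi^{<\square}$ be the same expression with only the boxes before $\square$. Define
\begin{align*}
w(\pi)&=\prod_{\square\in\nu}\Exp\left(\frac{1-q_a^{-1}}{1-q_c}\Big(\frac{I_\pi^{<\square}}{x_\square(\pi)}-\frac{I_0^{<\square}}{x_\square(0)}\Big)\right),\\
\Psi_\nu(T)&=\sum_\pi w(\pi)\,T^{|\pi|}\,\sV([h_a]I_\pi),\qquad
\sD_\nu=\prod_{\square\in\nu}\big(-(q_aq_c)^{1/2}x_\square(0)\big).
\end{align*}
The arguments of $\Exp$ are Laurent polynomials. The proof below shows that they have no constant term.

\begin{theorem}\label{thm:three}
The covectors of degree $n$ on the leg of weight $u=h_c$ have a basis $\gamma_\nu(t)$, $|\nu|=n$, over $\widehat K$, such that
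$$V_a^{\gamma_\nu(t)}(t)=\Psi_\nu(T),\qquad\gamma_\nu(t+u)=\sD_\nu^{-1}\gamma_\nu(t).$$
\end{theorem}

\begin{proof}
It is enough to show, for all $t$, that $\Psi_\nu(T)\vac=V_a^\gamma(t)\vac$ for some $\gamma$. To see this, put $X_\square=(q_aq_c)^{1/2}x_\square(\pi)$. By (\ref{eq:ope}), the two products of $\sV([h_a]I_\pi)$ and $\sV([u]Y)$ contain, besides the factors $\cZ_{ac}$, the factors $\prod(1-Y_i/X_\square)$ and $\prod(1-X_\square/Y_i)$. So $\Psi_\nu(T)$ and $\sD_\nu^{-m}\Psi_\nu(q_c^{-m}T)$ are related as in (\ref{eq:move}). Choose $\gamma$ so that the second operator agrees with $V_a^\gamma(t-mu)$ on $\vac$. Then the first agrees with $V_a^\gamma(t)$ in degrees $\le m$. By Lemma \ref{lm:inj}, $\gamma$ does not depend on $m$, and both formulas follow. The $\gamma_\nu$ are independent because the vectors $\Psi_\nu(0)\vac$ are.

For $n=1$ we have $w(j)=q_a^{-j}(q_aq_c;q_c)_j/(q_c;q_c)_j$. Substitute $\Psi_{(1)}$ in (\ref{eq:n1}). By the $q$-binomial theorem, the coefficient of $e_m$ is
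$$\big(-(q_aq_c)^{1/2}\big)^m\,(Tq_c^{m+1};q_c)_\infty\big/(Tq_c^m/q_a;q_c)_\infty.$$
These numbers satisfy (\ref{eq:ratio}), which settles this case.

Let $n\ge2$. Let $\tilde\nu$ be a partition of $n$, with last box $(i,j)$, and let $\nu$ be the rest. Put $x_0=q_b^{-i}q_d^{-j}$. We use the product $V_b[Y]V_a[1]\vac$ as in Lemma \ref{lm:rat}, with $Y=1/Q$. Take the split column with $\gamma_{(1)}$ on the left and $\gamma_\nu$ on the right. Put $y=Y(q_b/q_a)^{1/2}$ and
$$B(x)=\frac{(q_cx/y;q_c)_\infty}{(q_bq_cx/y;q_c)_\infty},\quad
B_\pi=\prod_\square\frac{B(x_\square(\pi))}{B(x_\square(0))},\quad
E_\pi(x)=\Exp\frac{(1-q_a^{-1})I_\pi}{(1-q_c)\,x}.$$
By induction and (\ref{eq:ope}), this column is a scalar multiple of
\begin{equation}\label{eq:split}
\sum_{\pi}\sum_{l\ge0}T^{|\pi|+l}w(\pi)B_\pi\frac{B(yq_c^l)}{B(y)}\frac{E_\pi(yq_c^l)}{E_0(y)}\,\sV(J_{\pi,l})\vac,
\end{equation}
where $J_{\pi,l}=[h_b]Y+[h_a]\big(I_\pi-(1-q_b^{-1})(1-q_d^{-1})yq_c^l\big)$. Each coefficient of $T$ is a rational function of $y$.

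A monomial $x'$ of $(1-q_a^{-1})I_\pi$ contributes $1/(x'/x;q_c)_\infty$ to $E_\pi(x)$. The monomials that lie in $x_0q_c^{\bZ}$ add up to
$$x_0\big(q_c^{\pi_{i-1,j}}+q_c^{\pi_{i,j-1}}-q_c^{\pi_{i-1,j-1}}\big),$$
with nonexistent boxes omitted. So $E_\pi$ has a simple pole at $x_0q_c^k$ if adding the entry $k$ to $\pi$ gives a reverse plane partition $\tilde\pi$. Otherwise it has no pole there, and for $k<0$ it has no zero either. By definition, $w(\tilde\pi)/w(\pi)$ is the value of $E_\pi(xq_c^k)/E_0(x)$ at $x=x_0$.

For $m\ge1$, the ratios of values of $B$ in (\ref{eq:split}) are finite and nonzero at $y=x_0q_c^{-m}$. So the residue of (\ref{eq:split}) at this point is a nonzero multiple of
\begin{equation}\label{eq:pure}
\sum_{\tilde\pi}T^{|\tilde\pi|}w(\tilde\pi)B_{\tilde\pi}\,\sV([h_b]Y+[h_a]I_{\tilde\pi})\vac.
\end{equation}
The relations among the rows may be taken polynomial in $Q$ and $T^{1/2}$. Each holds for (\ref{eq:split}). Hence it holds for (\ref{eq:pure}) at infinitely many values of $y$, and so identically. But (\ref{eq:pure}) is a scalar multiple of $V_b[Y]\Psi_{\tilde\nu}(T)\vac$. Proposition \ref{pr:rel}(c), with scalars extended from $K$ to $\widehat K$, finishes the proof.
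\end{proof}

\begin{lemma}\label{lm:conv}
Give $q_b,q_c,q_d$ algebraically independent complex values, and fix $\nu$. If $|q_c|<1$, then $w(\pi)=O(|q_a|^{-|\pi|})$. If $|q_c|>1$, then $w(\pi)=O(1)$.
\end{lemma}

\begin{proof}
The term $1$ of $I_\pi^{<\square}$ contributes
$$\prod_{l=1}^{\pi_\square}\frac{1-q_c^{-l}/(q_ax_\square(0))}{1-q_c^{-l}/x_\square(0)},$$
which has the stated growth. A pair of boxes contributes a product of values $f(xq_c^l)^{\pm1}$ over an interval of integers $l$. Here $x$ is fixed and $f(x)=\Exp\big(x(1-q_a^{-1})(1-q_b^{-1})(1-q_d^{-1})\big)$. Since $f(0)=f(\infty)=1$, such products are bounded. The boundedly many binomials that vanish cancel each other and are omitted.
\end{proof}

\section{Integrality}\label{sec:int}

\subsection{Change of framing}

\begin{proposition}\label{pr:frame}
In the Schur basis, every irreducible factor of a denominator of $U_{ij}^{-1}U_{ik}$ is cyclotomic. Its direction is one of $\ep_1,\dots,\ep_5$, or $\ep_j+\theta\ep_i$ or $\ep_k+\theta\ep_i$ with $0\le\theta\le1$. In particular $U_{ij}^{-1}U_{ik}$ is invertible over $R$.
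\end{proposition}

\begin{proof}
We use induction on the degree $n$. Put $\sh=(t+u,t',h_b,h_d)$ and $\sh^+=\sh+u(e_0-e_1)$, where $e_0,\dots,e_3$ are the unit vectors. Every change of framing has the form $U(u;\sh^+)s_\mu=\sum_{\mu'}\sM_{\mu\mu'}U(u;\sh)s_{\mu'}$. We must show that the poles of $\sM$ have directions
\begin{equation}\label{eq:dirs}
u,\quad\sh_0+\theta u,\quad\sh_1-\theta u,\quad\sh_2,\quad\sh_3\qquad(0\le\theta\le1).
\end{equation}
Let $\sP_{\mu\nu}(T)$ be the value of $\gamma_\nu(t)$ on $U(u;\sh)s_\mu$, and let $\sD=\mathrm{diag}(\sD_\nu)$. Theorem \ref{thm:three} gives
\begin{equation}\label{eq:qdiff}
\sM=\sP(q_cT)\,\sD\,\sP(T)^{-1}.
\end{equation}

\emph{Step 1: expansion in $T$.} Let $\mathsf C$ be the matrix whose columns are the coordinates of degree $<n$ of the vectors $\Psi_\nu(T)\vac$. Apply Lemma \ref{lm:span} to the legs $u$ and $t$, and the induction hypothesis to the leg $t$. We get $\sP=\mathsf A\mathsf C$ and $\mathsf C=\mathsf B\sP$. The matrices $\mathsf A,\mathsf B$ over $K$ have only cyclotomic denominators, of directions
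\begin{equation}\label{eq:mult}
t,\quad t'+\theta t,\quad u+\theta t,\quad h_b,\quad h_d.
\end{equation}

Let $R_0$ be $\bZ[q_e^{\pm1/2}]$ with all its cyclotomic elements inverted. Let $\widetilde H_\nu$ be the modified Macdonald polynomials with parameters $q_b^{-1},q_d^{-1}$, and put $\mathsf m=(1-q_b^{-1})(1-q_d^{-1})$. Tesler's identity \cite[Theorem I.2]{GHT} states that, for the zero filling of $\nu$,
$$\Exp(I_0X/\mathsf m)=\nabla\big(\Exp(-X/\mathsf m)\,\widetilde H_\nu[X+1]\big).$$
Here $\nabla$ is diagonal on the $\widetilde H_\mu$, with signed monomials as eigenvalues. The $\widetilde H_\mu$ form a basis over $R_0$, since they are integral and orthogonal with unit norms. The map that sends $F$ of degree $n$ to the part of $F[X+1]$ of degree $<n$ is a split injection over $\bZ$. Indeed, its transpose is onto, because the complete symmetric functions generate the ring.

It follows that $\mathsf C$ at $T=0$ has a left inverse over $R_0$. So $\sP$ and $\sM$ are invertible over $R_0((T^{1/2}))$.

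\emph{Step 2: a domain without new poles.} The vertex with weights $(t+2u,t',-u,h_b,h_d)$ gives a matrix $\sP^*$ of the same kind for $U(-u;\sh)$. Put $\delta=\det\sP\det\sP^*$. By (\ref{eq:qdiff}) and the pairing in Proposition \ref{pr:two}, the quotient $\delta(q_cT)/\delta(T)$ is a signed monomial times a product of factors $[k\sh_e]^{\pm1}$ and $[k\sh_e^+]^{\pm1}$. Consider the domain
$$\cD=\{|q_c|<1,\ \ |q^{t'}|>1,\ \ 0<|T|<|q_c|^n\}.$$
Fix algebraically independent values of $q_b,q_c,q_d$. Since $q^{t'}=q_a/T$, this cuts out a punctured disc in $T$. On it the series in $\sP$ and $\sP^*$ converge, by Lemma \ref{lm:conv}, and the quotient has no zeros or poles. Near $T=0$ the function $\delta$ has none either. By iterating $T\mapsto q_cT$, we see that $\delta$ has no zeros or poles on the disc.

Hence the poles of $\sM^{\pm1}$ on the disc come from (\ref{eq:mult}) and its analogue for $\sP^*$, at $T$ or at $q_cT$. We conclude the following.

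\smallskip
$(\star)$ \emph{Let $\phi$ be an irreducible factor of a denominator of $\sM^{\pm1}$ that involves $T$ and has a zero in $\cD$. Then $\phi$ is cyclotomic. Its direction lies in the span of $t,t',u$, and is not $t'+\theta u$ with $\theta>0$.}
\smallskip

\emph{Step 3: all factors are cyclotomic.} By Step 1 and Fatou's lemma over the factorial ring $R_0$, the lowest coefficient in $T$ of any denominator factor $\phi$ is a unit of $R_0$. This settles the factors without $T$, and it excludes integer primes. Suppose that $\phi$ involves $T$ and has no zero in $\cD$. Let the $q_e$ tend to the unit torus. By Hurwitz's theorem, $\phi$ has no zero with $0<|T|<1$ at almost every point of that torus. Jensen's formula gives $m(\phi)=0$, so $\phi$ is cyclotomic.

\emph{Step 4: the directions.} Write the direction of $\phi$ as $\sum x_e\sh_e+ku$. Call $e_i-e_j$ \emph{good} if $x_i\ne x_j$ and the other two $x_e$ also differ. If $e_0-e_1$ is good, then $\phi$ involves $T$, and we can place a zero in $\cD$ by solving for $q_b$. This contradicts $(\star)$. By symmetry, no shift of $\sh$ by $u$ times a good vector produces a pole along $\phi$. If no three $x_e$ are equal, $e_0-e_1$ is a sum of good vectors, so $\sM$ has no such pole. Hence the direction is $u$ or $\sh_e+\theta u$.

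For $e=1$, statement $(\star)$ gives $\theta\le0$. By Proposition \ref{pr:two}, $\sM$ is adjoint to the change from $\sh^+$ to $\sh$ for the weight $-u$, and the pairings have poles only in the directions $\sh_e,\sh_e^+$. Applying $(\star)$ to that change gives $\theta\ge-1$. The same bounds hold for $\sM^{-1}$. Exchanging the indices $0$ and $1$ inverts $\sM$, so for $e=0$ we get $0\le\theta\le1$.

For $e=2,3$, carry out the shifts by $e_0-e_e$ and $e_e-e_1$ in both orders. One order gives $\theta\in[-1,0]$ and the other gives $\theta\in[0,1]$. So $\theta=0$, and (\ref{eq:dirs}) is proved.
\end{proof}

In particular, the truth of (\ref{eq:five}) does not depend on the choice of the $j(i)$.

\subsection{Three legs}
We show that $\cW\in R$ if at most three legs are nonempty. Let $\gamma$ belong to the basis dual to $U(u;\sh)s_\mu$. Compute $V_a^\gamma(t)$ from (\ref{eq:move}), (\ref{eq:two}) and Proposition \ref{pr:frame}. This shows that all its denominators are cyclotomic. It also shows that those without $T$ have directions $h_a=t+t'$, $h_b$, $h_c$ or $h_d$.

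To treat the others, write $V_a^\gamma=\sum_\nu\Psi_\nu(T)(\sP^{-1})_{\nu\mu}$ and take $|q_c|<1$. Iterating (\ref{eq:qdiff}) towards $T=0$ and using (\ref{eq:dirs}), we see that the poles of $\sP^{-1}$ in $T$ have directions $t+\theta u$ with $\theta\ge1$, or $t'-\theta u$ with $\theta\geq0$. By Lemma \ref{lm:conv}, any matrix element of $\Psi_\nu$ converges for $|q^{t'}|>|q_c|^{-N}$, for some $N$.

A cyclotomic factor whose direction is not in the span of $t'$ and $u$ has zeros in this region. So a pole involving $T$ has direction $t+\theta u$ with $\theta\ge0$, or has direction in that span. Now exchange the legs $t$ and $t'$, which changes $\gamma$ by a matrix invertible over $R$. This shows that a pole of the second kind has direction $t'+\theta u$ with $\theta\ge0$. All these factors are units of $R$.

\subsection{Four and five legs}
We use induction on the number of nonempty legs. By Proposition \ref{pr:rat}, $\cW=N/F$ with $N,F\in\cA$ coprime. Choose two nonempty legs $i,j$. Specialize to a generic point of the hyperplane $\ep_i=m\ep_j$, where $m$ is a large integer, and denote specialization by a subscript $m$.

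No denominator of $R$ vanishes on this hyperplane, and $F_m\ne0$. The operators $U$ specialize, by the remark after Lemma \ref{lm:span}. They remain invertible by (\ref{eq:two}) and Lemma \ref{lm:inj}, whose proof still applies.

On the hyperplane, a part $d$ on leg $j$ has the same argument as a part $md$ on leg $i$. So any covector $\gamma_i\otimes\gamma_j$ has the same slice as a covector $\gamma$ on leg $i$ alone. Suppose that $\gamma_i,\gamma_j$ are dual to basis vectors $Us_\nu$. Apply $\gamma$ to the slices on leg $i$ of such covectors on a third leg. The values are coefficients $\cW$ with three legs, so they lie in $R_m$. By Lemma \ref{lm:span}, $\gamma$ is defined over $R_m$. The induction hypothesis now gives
\begin{equation}\label{eq:spec}
N_m/F_m\in R_m.
\end{equation}

Put $x=q^{\ep_i/2}$ and $y=q^{\ep_j/2}$, so that the specialization is $x=y^m$. The ideal $(N,F)$ contains a nonzero element free of $x$. So only finitely many irreducibles $\phi$ ever divide both $N_m$ and $F_m$. Suppose that one does so for infinitely many $m$ and is not a cyclotomic polynomial in $y$. Then the $y^m$ are distinct modulo $\phi$, so $\phi$ divides both $N$ and $F$, which is impossible. With (\ref{eq:spec}), it follows that $F_m$ is a unit of $R_m$ for all large $m$.

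In particular $F_m$ is a product of cyclotomic factors. Specialize it further to one variable, with exponents so general that no short integer relation appears and no factor becomes constant. Lawton's theorem gives $m(F)=0$. So $F$ is a product of cyclotomic factors.

Let $\sum x_a\ep_a$ be the direction of one of them. For all large $m$, its image is proportional to a nonnegative combination of two weights. So either two of the three $x_a$ with $a\ne i,j$ are equal, or $x_i=x_j$ equals one of those three. This holds for every pair $i,j$ of nonempty legs, and at most one leg is empty. If no three $x_a$ were equal, we could choose such a pair with $x_i\ne x_j$ and the other three distinct. Hence three $x_a$ are equal, and the direction can be written as $x_k\ep_k+x_l\ep_l$. Choosing $i,j$ different from $k,l$ gives $x_kx_l\ge0$. Thus $F$ is a unit of $R$, and Theorem \ref{thm:main} is proved.

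\subsection{Proof of Theorem \ref{thm:GV}}
Insert (\ref{eq:five}) at every fixed point in the localization formula. The vertices contribute the coefficients $\cW$. An edge with tangent weight $t$ and normal weights $n_b$ contributes $\langle U(t;h)s_\mu,U(-t;h')s_\nu\rangle$, where $h\equiv h'\equiv n$ modulo $\bZ t$. By Propositions \ref{pr:two} and \ref{pr:frame}, this is an element of $K$ with cyclotomic denominators of directions $t$ and $n_b+\theta t$, $\theta\in\bQ$.

Each vertex identity and each edge identity is universal in the weights. None of these denominators vanishes when the weights at a fixed point are pairwise independent. So the identities specialize to the given action. Hence the disconnected Gromov--Witten series has coefficients in the ring described in the theorem. This ring is a $\lambda$-ring, so the series equals $\Exp\sum_\beta\Omega_\beta Q^\beta$ with all $\Omega_\beta$ in it. \qed

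\section{Examples}\label{sec:ex}

\subsection{Zhou's case}
Take $\ep=(x,y,-x-y,\sqrt{-1},-\sqrt{-1})$. Mumford's relation removes the last two Hodge classes. With two legs, $G^\bullet$ becomes Zhou's series up to a rescaling of each $p_k^\pm$. The substitution
$$p_k\mapsto(-1)^{k-1}p_k\big/\big([k(x+y)][k\sqrt{-1}]\big)$$
turns the exponential in (\ref{eq:two}) into the one in (\ref{eq:Zhou}). By uniqueness, $U_{12}$ and $U_{21}$ become Zhou's framing operators, up to these rescalings.

\subsection{Parts equal to one}
Let $G_I$ be $G_{\vec\mu}$ with $\mu^i=(1)$ for $i\in I$ and the other partitions empty. Formula (\ref{eq:two}) and the case $n=1$ of Theorem \ref{thm:three} give
$$\frac{G_{12}}{G_1G_2}=\frac{[\ep_3][\ep_4][\ep_5]}{[\ep_1+\ep_2]},\qquad\frac{G_{123}}{G_1G_2G_3}=[\ep_4]^2[\ep_5]^2.$$
Both agree with the predictions of \cite{GPS}.

\subsection{Chains of rational curves}
By Proposition \ref{pr:two} and (\ref{eq:ope}), a chain of vertices with any indices $a_1,\dots,a_m$ has partition function
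$$\langle0|V_{a_1}[Y_1]\cdots V_{a_m}[Y_m]\vac=\Exp\sum_{i<j}\frac{[h_{a_i}][h_{a_j}]}{[h_0][h_1][h_2][h_3]}\frac{Y_j}{Y_i}.$$
For example, $V_0V_0$ is $\cO(-2)\oplus\cO^3\to\bP^1$. It has $\Omega_1=[h_0]/([h_1][h_2][h_3])$ and $\Omega_d=0$ for $d>1$.

\end{document}
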